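\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theoremLetter}{Theorem}
\renewcommand{\thetheoremLetter}{\Alph{theoremLetter}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Af}{\mathbb A_f}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}\newcommand{\EE}{\mathbb E}\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}\newcommand{\dR}{\mathrm{dR}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Hom}{Hom}
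\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Gal}{Gal}

\title[Special cycles and transcendence of periods]{Special cycles of large codimension and transcendence of periods over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of the analytic subgroup theorem for orthogonal Shimura varieties over totally real fields, with any number of indefinite places. At an algebraic point, every $\Qb$-linear relation among the periods of a rational class at one real place comes from a sub-Hodge structure. These periods are quadratic in the periods of an abelian variety.

It follows that a non-CM algebraic point of a Hilbert modular variety is determined by any one of its coordinates, and that $\pi\langle f,f\rangle$ is transcendental for every weight $2$ newform $f$ on $\Gamma_0(N)$. The key input is an extrapolation between special cycles of large codimension.
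\end{abstract}

\maketitle
\tableofcontents

\part*{Preliminary}

\section{Introduction}

The formula of Chowla and Selberg computes the periods of a CM elliptic curve from the derivative of a Dirichlet $L$-function. Kudla's program places it in a family of identities for heights of special cycles on orthogonal and unitary Shimura varieties. In the co-rank $1$ arithmetic Siegel--Weil formula of Chen \cite{Che24}, for instance, the horizontal terms are sums of Faltings heights, and the Archimedean part of each height is the logarithm of a period.

The arithmetic nature of these periods is a separate problem. Linear relations among periods of abelian varieties are completely understood, by work of Schneider \cite{Sch37}, Baker \cite{Bak75}, and W\"ustholz \cite{Wus89}. But the numbers which enter Faltings metrics and Petersson norms are \emph{quadratic} in abelian periods. They are in general not periods of a commutative algebraic group, and W\"ustholz's theorem does not apply to them.

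We use special cycles to study these numbers. As in \cite{Che24}, we consider many isogenous points on Shimura varieties of arbitrarily large dimension. Here they play the role that torsion points play in Baker's method.

\subsection{Periods on orthogonal Shimura varieties}\label{ssec:periods}
Fix a totally real field $F$ of degree $d$ with ring of integers $\OO$, and regard $\Qb$ as a subfield of $\C$. Let $V$ be a non-degenerate quadratic space of dimension $n$ over $F$, with pairing $(-,-)$. We assume that each $V_\sigma=V\otimes_{F,\sigma}\R$ is either positive definite or of signature $(n-2,2)$.

Let $\DD$ be the space of tuples $x=(x_\sigma)$ of oriented negative planes $x_\sigma\subseteq V_\sigma$, one for each indefinite place. A point $x$ defines a weight $0$ Hodge structure on the $\Q$-vector space $V$. The two isotropic lines of $x_\sigma\otimes\C$ have types $(1,-1)$ and $(-1,1)$, and the orthogonal complement of the planes has type $(0,0)$. A \emph{Hodge vector} is an element of $V$ of type $(0,0)$. For $\gamma\in V$, let $V_\gamma$ be the smallest $F$-stable sub-Hodge structure containing $\gamma$.

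We call $x$ \emph{algebraic} if it maps to a $\Qb$-point of the Shimura variety of $\Res_{F/\Q}\SO(V)$. The fiber at $x$ of the flat automorphic bundle attached to $V$ is then a $\Qb$-structure
\[
V_{\dR}=\bigoplus_\sigma V_{\dR,\sigma}\quad\text{on}\quad V\otimes_\Q\C=\bigoplus_\sigma V_\sigma\otimes_\R\C .
\]
The \emph{periods} of $x$ at $\sigma$ are the complex numbers $(\gamma,\eta)$, for $\gamma\in V$ and $\eta\in V_{\dR,\sigma}$.

\subsection{Main results}

\begin{theoremLetter}[Linear relations among periods]\label{thm:A}
Let $x$ be algebraic, let $\sigma$ be any real place of $F$, and let $\gamma\in V$ and $\eta\in V_{\dR,\sigma}$.
\begin{enumerate}
\item If $(\gamma,\eta)=0$, then $\eta$ is orthogonal to $V_\gamma$.
\item If $\eta$ is orthogonal to all Hodge vectors, then $(\gamma,\eta)$ is zero or transcendental.
\end{enumerate}
\end{theoremLetter}

In particular, suppose $V$ is irreducible as a Hodge structure with $F$-action, and $n\ge2$. For any $\gamma\neq0$ and any basis $\eta_1,\dots,\eta_n$ of $V_{\dR,\sigma}$, the numbers
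\begin{equation}\label{eq:indep}
1,\ (\gamma,\eta_1),\ \dots,\ (\gamma,\eta_n)
\end{equation}
are then linearly independent over $\Qb$. This is predicted by Grothendieck's period conjecture. The place $\sigma$ may be definite.

Theorem \ref{thm:A} has a consequence for special cycles themselves. For an indefinite place $\sigma$, set $\DD_\sigma(\gamma)=\{x\in\DD: x_\sigma\perp\gamma\}$. Kudla's special cycle is the image of $\bigcap_\sigma\DD_\sigma(\gamma)$. When there are several indefinite places, the image of a single $\DD_\sigma(\gamma)$ is typically a transcendental hypersurface. We determine its algebraic points.

\begin{theoremLetter}[Partial special divisors]\label{thm:B}
Every algebraic point $x\in\DD_\sigma(\gamma)$ lies on a Shimura subdomain contained in $\DD_\sigma(\gamma)$. More precisely, there is a decomposition $V=U\oplus U^\perp$ over $F$ such that $\gamma\in U$, the space $U_\sigma$ is positive definite, and each plane $x_{\sigma'}$ lies in $U_{\sigma'}$ or in $U^\perp_{\sigma'}$.
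\end{theoremLetter}

We now specialize to abelian varieties with \emph{real multiplication} by $F$, meaning $\dim A=d$ and $F\subseteq\End^0(A)$. For $\tau=(\tau_\sigma)$ in the product $\mathfrak H^d$ of upper half-planes, set $A_\tau=\C^d/(\OO+\OO\tau)$.

\begin{corollary}\label{cor:leaf}
Suppose $A_\tau$ and $A_{\tau'}$ are defined over $\Qb$, and $A_\tau$ does not have complex multiplication. If $\tau_\sigma=\tau'_\sigma$ for one place $\sigma$, then $\tau=\tau'$.
\end{corollary}

Thus each leaf of the foliation $\{\tau_\sigma=\text{constant}\}$ on a Hilbert modular variety contains at most one non-CM algebraic point.

For $A$ over $\Qb$ with real multiplication, the $\sigma$-eigenspace $H^1_{\dR}(A)_\sigma$ has a basis $\alpha_1,\alpha_2$ with $\alpha_1$ holomorphic. For $a\in H_1(A(\C),\Q)$, write $\omega(a)=\int_a\alpha_1$ and $\eta(a)=\int_a\alpha_2$.

\begin{corollary}\label{cor:quadratic}
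Let $A$ and $A'$ be non-CM abelian varieties over $\Qb$ with real multiplication by $F$. Let $a$ and $a'$ be nonzero rational homology classes on them, and form all periods at the same place $\sigma$.
\begin{enumerate}
\item The numbers $\pi,\ \omega(a)^2,\ \omega(a)\eta(a),\ \eta(a)^2$ are linearly independent over $\Qb$.
\item If $A$ and $A'$ are not $F$-linearly isogenous, the same holds for
\[
\pi,\quad\omega(a)\omega(a'),\quad\omega(a)\eta(a'),\quad\eta(a)\omega(a'),\quad\eta(a)\eta(a').
\]
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:Faltings}
Let $A$ over $\Qb$ have real multiplication by $F$, and let $a_1,a_2$ be an $F$-basis of $H_1(A(\C),\Q)$. Then $\pi^{-1}\operatorname{Im}\big(\overline{\omega(a_1)}\,\omega(a_2)\big)$ is transcendental for every $\sigma$. In particular, for every newform $f$ of weight $2$ on $\Gamma_0(N)$, the number
\[
\pi\langle f,f\rangle=\pi\int_{\Gamma_0(N)\backslash\mathfrak H}|f|^2\,dx\,dy
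\]
is transcendental.
\end{corollary}

Up to an algebraic factor, the first number is the $\sigma$-component of the Faltings metric, normalized as in \cite{Che24}.

\begin{remark}
Theorem \ref{thm:A} concerns one class $\gamma$ at a time. We do not treat relations $\sum_i(\gamma_i,\eta_i)=0$ involving several independent classes or several places. For algebraic groups one reduces to a single class by taking powers, but $V\oplus V$ no longer has the required signatures. The full quadratic case of the period conjecture is therefore not proved here.
\end{remark}

\subsection{Previous work}
We refer to Huber--W\"ustholz \cite{HW22} for linear relations among $1$-periods. Cohen \cite{Coh96} and Shiga--Wolfart \cite{SW95} deduced from W\"ustholz's theorem that algebraic points with algebraic period coordinates are CM. Corollary \ref{cor:leaf} is of a different kind, since the common coordinate $\tau_\sigma$ is not assumed algebraic.

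For $F=\Q$, the Hodge structures of Section \ref{ssec:periods} include those of K3 surfaces. Bost and Charles \cite{BC16} proved the period conjecture for divisor classes on abelian varieties and K3 surfaces. In our terms, a class which is not Hodge has \emph{some} transcendental period. At CM points, Gao--Ullmo--Yafaev \cite{GUY24} obtain the transcendence of certain individual quadratic periods from W\"ustholz's theorem, and propose a hyperbolic analytic subspace conjecture. For elliptic curves, Chudnovsky \cite{Chu84} proved that $\pi/\omega$ and $\eta/\omega$ are algebraically independent, which does not decide the nature of $\omega^2/\pi$ in the non-CM case. We have not found the results above in the published literature.

Several ingredients of our method are borrowed. Extrapolation to division points, with a loss of multiplicity at each step, goes back to Baker, Coates, and Masser (see \cite{Bak75,Mas75}). Hecke translates were used for transcendence in \cite{BDGP96}. Our vector fields are the orthogonal analogues of the higher Ramanujan vector fields of Fonseca \cite{Fon17}. Enlarging $V$ by a definite space is a standard device for orthogonal Shimura varieties \cite{Kud97,Mad15}.

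\subsection{Strategy}
Suppose $V=V_\gamma$ and $(\gamma,\eta)=0$ with $\eta\neq0$. We embed $V$ in $W=V\oplus P$, where $P$ is totally definite of very large rank $8k$. Each lattice $L\subseteq W$ in a fixed genus gives a point isogenous to $x$, lying on a special cycle of large codimension. We group these points according to the lattice $\Lambda=L\cap V$.

The points with $\Lambda=Y\Lambda_0$ resemble the $Y$-torsion of a group of dimension about $8dnk$. Through a typical point there passes a sphere, obtained by rotating $\gamma$ into $P$, which contains a fine net of points of smaller denominator (Proposition \ref{prop:sphere}). These rotations fix $\eta$. The condition which makes a point typical involves only the projection of $L$ to $P$, so it is invariant under Galois conjugation.

We construct an automorphic function which vanishes to high order along the stabilizer of $\eta$, at all points of small denominator. The spheres let us increase the denominator in the direction $\gamma$, and Galois conjugation supplies the other directions. The stabilizer has codimension about $8k$, while the whole extrapolation uses up a number of dimensions independent of $k$. For large $k$, the function acquires too many zeros.

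\subsection{Outline}
Section \ref{sec:conv} collects preliminaries and fixes the setup. In Part \ref{part:cycles}, we bound heights (Section \ref{sec:frames}) and construct the needed points on special cycles (Section \ref{sec:points}). In Part \ref{part:main}, we prove Theorem \ref{thm:A} (Section \ref{sec:proof}) and deduce the other results (Section \ref{sec:consequences}).

\section{Conventions on lattices and Hodge structures}\label{sec:conv}

\subsection{Sums of squares}
Write $Q(v)=(v,v)$. Lattices are $\OO$-lattices, and $L$ is \emph{even} if $Q(L)\subseteq2\OO$. The dual $L^\vee$ and the determinant $\det L$ are formed with the pairing $\tr_{F/\Q}(-,-)$. On a totally definite space we use the norm $|p|^2=\tr_{F/\Q}Q(p)$.

Set $\EE=E_8\otimes_\Z\OO$. This lattice is even and unimodular over $\OO$, so it is an orthogonal summand of any even lattice containing it. Fix roots $e,e'\in E_8$ with $(e,e')=1$, and five pairwise orthogonal roots $e_1,\dots,e_5$. We use two known facts.
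\begin{itemize}
\item[(T)] If the dual of a Euclidean $\Z$-lattice of rank $r$ has no nonzero vector shorter than $1/\lambda$, then the lattice has covering radius at most $r\lambda$ \cite{Ban93}.
\item[(S)] For every integer $N\ge1$, each point of the sphere $y_1^2+\dots+y_5^2=N$ is within $O(N^{3/10})$ of an integral point of that sphere. This is a weak form of \cite[Theorem 1.2]{Sar19}.
\end{itemize}
A symmetric matrix over $\OO$ is \emph{even} if its diagonal lies in $2\OO$. We write $\|S\|$ for the largest absolute value of a conjugate of an entry of $S$.

\begin{lemma}\label{lem:fill}
There are constants $j_0$ and $C_0$, depending only on $F$ and $n$, with the following property. If $r\le n$, if $S$ is an even symmetric $r\times r$ matrix over $\OO$, and if $q\ge C_0\|S\|$ is a rational integer, then $2qI+S$ is the Gram matrix of $r$ vectors in $\EE^{j_0}$.
\end{lemma}
\begin{proof}
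Let $\mathcal S$ be the monoid of Gram matrices of $r$-tuples in powers of $\EE$. It contains $2I$. For $a,a'\in\OO^r$, comparing the tuples $(a_ie+a'_ie')$, $(a_ie)$ and $(a'_ie')$ shows that $a\,{}^ta'+a'\,{}^ta\in\mathcal S-\mathcal S$. So $\mathcal S$ generates the group of even symmetric matrices.

Every totally positive definite matrix over $F$ has a positive integer multiple in $\mathcal S$: diagonalize it, and write totally positive elements as sums of squares. Given $S\in\mathcal S$, we therefore have $\nu(2qI-S)\in\mathcal S$ for some positive integers $q,\nu$. Adding $(\nu-1)S$ gives $2\nu qI-S\in\mathcal S$.

Hence, for a $\Z$-basis $(S_i)$ of the even symmetric matrices, there is an integer $q_0$ with $2q_0I\pm S_i\in\mathcal S$ for all $i$. If $q\ge C_0\|S\|$ for suitable $C_0$, then $2qI+S$ is a non-negative integral combination of these matrices and $2I$. Write each coefficient as a sum of four squares.
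\end{proof}

\subsection{Functoriality and Galois action}\label{ssec:Galois}
Shimura varieties and their standard principal bundles have canonical models. These are functorial in the Shimura datum, and the Hecke action, the flat connection, and the Hodge filtration are defined over the reflex field \cite[Chapters II and III]{Mil90}.

Let $x$ be algebraic, with Mumford--Tate group $M$. Then $x$ gives a $\Qb$-point of the Shimura variety of $M$, since the map to the ambient Shimura variety is finite. So the formation of $V_{\dR}$ extends to a tensor functor on representations of $M$. For Hodge structures built from abelian varieties, it agrees with algebraic de Rham homology. In particular, algebraicity and $V_{\dR}$ are compatible with passing to an $F$-stable sub-Hodge structure (which is non-degenerate), and with adding a totally definite space of Hodge vectors.

For a large enough number field $E$, set $\Gamma=\Gal(\Qb/E)$. There is a continuous homomorphism $\rho\colon\Gamma\to M(\Af)$ with
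\begin{equation}\label{eq:rho}
\theta[x,g]=[x,\rho(\theta)g]\qquad(\theta\in\Gamma)
\end{equation}
on all of these Shimura varieties. The next argument is a variant of those used by Tankeev and Andr\'e for K3 surfaces (see \cite{And96}).

\begin{lemma}\label{lem:span}
Assume $V=V_\gamma$. For every finite place $\mathfrak l$ of $F$ and every open subgroup of $\Gamma$, the orbit of $\gamma$ spans $V_{\mathfrak l}$ over $F_{\mathfrak l}$.
\end{lemma}
\begin{proof}
We use the Kuga--Satake construction over $F$ \cite[2.3.9--2.3.10]{Del79}. Choose a CM quadratic extension $F'/F$, and set $H=C(V)\otimes_FF'$, where $C(V)$ is the Clifford algebra. At an indefinite place, give $H$ the complex structure defined by left multiplication with the volume element of $x_\sigma$. At a definite place, use one defined by $F'$. This is a polarizable Hodge structure whose Mumford--Tate group is a central extension of $M$. The associated abelian variety is therefore defined over $\Qb$.

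Left multiplication embeds $C(V)\cong\bigwedge_FV$ equivariantly in $\End(H)$. By Faltings \cite{Fal83}, the Galois module $V_{\mathfrak l}$ is semisimple, and any element of $\bigwedge V_{\mathfrak l}$ fixed by an open subgroup of $\Gamma$ is fixed by $M$.

We claim that every irreducible Galois submodule $V'\subseteq V_{\mathfrak l}$ is $M$-stable. It is either non-degenerate or totally isotropic. In the first case, an open subgroup fixes the top exterior power of $V'$, and the claim follows. In the second case, choose a Galois-stable complement $V''$ to $V'^\perp$, and dual bases $(v_i')$ and $(v_i'')$ of $V'$ and $V''$. The element $\sum v_i'\wedge v_i''$ is Galois-invariant, hence $M$-invariant. As an endomorphism of $V_{\mathfrak l}$ it has $V'$ as an eigenspace, and the claim follows again.

So the span of the orbit of $\gamma$ is $M$-stable. It contains $M(\Q)\gamma$, which spans $V_\gamma$ over $F$.
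\end{proof}

\subsection{Setup}\label{ssec:setup}
We prove Theorem \ref{thm:A}(1) by contradiction. Replacing $V$ by $V_\gamma$ and $\eta$ by its projection, we assume until the end of Section \ref{ssec:extrapolation} that
\begin{equation}\label{eq:assumption}
V=V_\gamma,\qquad\eta\neq0,\qquad(\gamma,\eta)=0 .
\end{equation}
Then $V\ne F\gamma$, so $V$ is indefinite at some place. Define integers
\begin{equation}\label{eq:constants}
\begin{gathered}
\alpha=3dn^2+7,\qquad\beta=21d^2n^2\alpha,\qquad s=n(\beta-\alpha),\qquad J=2^{s+1}\beta,\\
j_1=j_0+2,\qquad k_0=nJ+j_0+sj_1,\qquad k=2dn^2k_0 .
\end{gathered}
\end{equation}
They depend only on $F$ and $n$.

After scaling $\gamma$ by a rational number, choose a free even lattice $L_V\subseteq V$ with $(L_V,\gamma)=\OO$. Set
\begin{gather*}
P=\EE^k\otimes\Q,\qquad W=V\oplus P,\qquad L_0=L_V\oplus\EE^k,\\
G=\Res_{F/\Q}\SO(W),\qquad G_P=\Res_{F/\Q}\SO(P).
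\end{gather*}
Write $l_P$ for the projection of $l\in W$ to $P$, and extend $|\cdot|$ to a Euclidean norm on $W\otimes_\Q\R$. Fix an integer $\delta\ge1$ with $\delta L_0^\vee\subseteq L_0$, a neat principal congruence subgroup $K\subseteq G(\Af)$ for $L_0$, and a prime $\ell$ whose prime factors in $\OO$ are all principal.

We take $E$ large enough that $\eta$ and the finitely many objects chosen in Section \ref{sec:frames} are defined over $E$. We also arrange that $\Gamma$ preserves $L_V$, and that its $\ell$-adic image has connected Zariski closure. Implied constants, and constants named $C$ or $c$, may depend on all of these fixed data.

\begin{lemma}\label{lem:chain}
There are a free lattice $\Lambda_0\subseteq\delta L_V$ and an integer $c_0\ge1$ with the following property. For any powers $Z$ and $m$ of $\ell$, there is a chain of $n$ inclusions from $Z\Lambda_0$ down to $mZ\Lambda_0$, in which each consecutive pair is $\Gamma$-conjugate to a pair $\Lambda\supseteq\Lambda'$ satisfying
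\begin{equation}\label{eq:pair}
(\Lambda,\gamma^*)=\OO,\qquad\Lambda'=\{v\in\Lambda:(v,\gamma^*)\in m\OO\},\qquad\text{where }\gamma^*=\frac{\gamma}{c_0Z}.
\end{equation}
Each lattice in the chain has $O(m^{dn^2})$ conjugates under $\Gamma$.
\end{lemma}
\begin{proof}
There are $\theta_1,\dots,\theta_n\in\Gamma$ such that the vectors $\gamma_i=\rho(\theta_i)\gamma$ form a basis of $V_{\mathfrak l}$ for every $\mathfrak l\mid\ell$. Indeed, by Lemma \ref{lem:span}, each $\mathfrak l$ imposes a nonempty open condition on the $n$-th power of the connected Zariski closure.

Let $\Lambda_*$ be the lattice which equals $L_V$ away from $\ell$, and which is cut out at $\ell$ by the conditions $(v,\gamma_i)\in\OO\otimes\Z_\ell$. It is free by the choice of $\ell$. Take $\Lambda_0=c_0\Lambda_*\subseteq\delta L_V$. Starting from $Z\Lambda_0$, multiply the moduli of the $n$ conditions by $m$, one at a time. Conjugating the $i$-th pair by $\theta_i^{-1}$ gives \eqref{eq:pair}. The last claim holds because the stabilizer of $\Lambda_0$ is open and acts on these lattices through $\mathrm{GL}_n(\OO/m\OO)$.
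\end{proof}

\part{Special cycles}\label{part:cycles}

\section{The frame bundle}\label{sec:frames}

\subsection{Algebraic structure}
Let $\Sh$ be the Shimura variety of $G$ at level $K$, with domain $\DD_W$ and flat bundle $\mathcal W$ attached to $W$. The group $G(\C)$ acts on the compact dual of $\DD_W$. Set
\[
\Omega=\{h\in G(\C):hx\in\DD_W\},\qquad\PP(\C)=G(\Q)\backslash\Omega\times G(\Af)/K .
\]
This is the bundle over $\Sh$ of $F$-linear isometries $W_{\dR}\to\mathcal W$ which preserve orientations and Hodge filtrations. By Section \ref{ssec:Galois}, it is a smooth quasi-projective variety over $E$, compatibly with Hecke correspondences.

Let $\mathfrak g$ be the $E$-form of $\operatorname{Lie}G(\C)$ defined by $W_{\dR}$. The form $h^{-1}dh$ is the restriction to $\PP$ of the connection form on the standard principal bundle. It is thus algebraic over $E$, and it trivializes the tangent bundle of $\PP$. So the left-invariant vector field of each $X\in\mathfrak g$ is an algebraic vector field on $\PP$ over $E$.

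The points $z(g)=[1,g]$ are algebraic. By \eqref{eq:rho} and by definition,
\begin{equation}\label{eq:points}
\theta z(g)=z(\rho(\theta)g)\quad(\theta\in\Gamma),\qquad z(r^{-1}g)=[r,g]\quad(r\in G(\Q)).
\end{equation}

Let $\mathfrak h=\{X\in\mathfrak g:X\eta=0\}$, and fix an $E$-basis of $\mathfrak h$ extending one of $\mathfrak g_P=\operatorname{Lie}G_P$. The codimension of $\mathfrak h$ in $\mathfrak g$ is $n+8k-1$, so
\begin{equation}\label{eq:dim}
\dim\mathfrak h/\mathfrak g_P\le8k(dn-1)+dn^2 .
\end{equation}
A \emph{word} is a product of basis elements of $\mathfrak h$, viewed as a differential operator. We say that a regular function $f$ \emph{vanishes to order $T$} at $z$ if $(uf)(z)=0$ for every word $u$ of length less than $T$. If $f$ is right $G_P$-invariant and $p\in G_P(\Q)$, this condition is the same at $z(g)$ and at $z(pg)$, since $G_P$ normalizes $\mathfrak h$. We call two such points \emph{equivalent}.

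\subsection{Bounded functions}
\begin{lemma}\label{lem:functions}
There are right $G_P$-invariant regular functions $\phi_1,\dots,\phi_N$ on $\PP$ over $\Qb$ with the following properties.
\begin{enumerate}
\item The functions $h\mapsto\phi_i([h,1])$ are local coordinates on $G(\C)/G_P(\C)$ at the identity.
\item Each $\phi_i$ is bounded on $G(\R)\mathcal K\times G(\Af)$, for every compact $\mathcal K\subseteq\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal L$ be the tensor product of the Hodge lines at the indefinite places. A power of it extends to an ample bundle on the Baily--Borel compactification \cite{BB66}. The pullback of $\mathcal L$ to $\PP$ is trivial. So a section $\mathsf s_0$ of $\mathcal L^a$ gives a function on $\PP$, and a section $\mathsf s$ of $\mathcal L^a\otimes\mathcal W$ gives functions $h\mapsto\tr_{F/\Q}(\mathsf s,hv)$ for $v\in V_{\dR}$. These are $G_P$-invariant. For suitable large $a$, their ratios include local coordinates on $\Sh$, and the coordinates of $h|_V$ in a local frame of $\mathcal W$. Their differentials therefore span the cotangent space of $G(\C)/G_P(\C)$ at the identity.

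This remains true after multiplying all sections by one cusp form over $\Qb$ which does not vanish at $[x,1]$. The original sections have moderate growth by Koecher's principle \cite{BB66}, so the products are bounded on $G(\R)\times G(\Af)$. Finally, $\mathcal K\subseteq G(\R)\mathcal K'$ for a compact subset $\mathcal K'$ of the stabilizer of $x$ in $G(\C)$, and the sections transform under this stabilizer by finite-dimensional representations. This gives (2).
\end{proof}

\subsection{Heights}
Write $\mathrm h$ for the absolute logarithmic Weil height plus $1$. On a quasi-projective variety, it is taken with respect to a fixed projective embedding. Recall that $\mathrm h(\varphi(z))\ll\mathrm h(z)$ for any morphism $\varphi$.

Let $\mathcal F_D$ be the set of polynomials in the $\phi_i$ of degree at most $D$, with coefficients in $\{0,\pm1\}$. Fix a compact neighborhood $\mathcal K$ of $1$ in $\Omega$.

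\begin{lemma}\label{lem:derivatives}
Let $D\ge2$, let $f\in\mathcal F_D$, and let $u$ be a word of length at most $D$. Then $|uf|\le e^{O(D\log D)}$ on $G(\R)\mathcal K\times G(\Af)$. For every $z\in\PP(\Qb)$, we have
\[
\mathrm h\big((uf)(z)\big)\ll D\big(\log D+\mathrm h(z)\big).
\]
\end{lemma}
\begin{proof}
Write $u=X_1\cdots X_r$. The first bound follows from Lemma \ref{lem:functions}(2) and Cauchy's inequality for $f([he^{t_1X_1}\cdots e^{t_rX_r},g])$, on a polydisc of radius $c/D$.

For the second, cover $\PP$ by finitely many affine opens. On each, choose finitely many generators $y_a$ of the coordinate ring. After including some constants among them, all $\phi_i$ and all $Xy_a$ (for $X$ in our basis) are integral polynomials in the $y_a$. Then $uf$ is an integral polynomial in the $y_a$ of degree $O(D)$, whose coefficients have total size $e^{O(D\log D)}$.
\end{proof}

\begin{lemma}\label{lem:Hecke}
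Fix $g_0\in G(\Af)$ and a compact set $\mathcal C\subseteq G(\Q_\ell)$. For $r\ge1$ and $c_1,\dots,c_r\in\mathcal C$, we have $\mathrm h(z(g_0c_1\cdots c_r))\ll r^2$.
\end{lemma}
\begin{proof}
Consecutive points $[x,g_0c_1\cdots c_i]$ are related by one of finitely many Hecke correspondences. These extend to finite correspondences of the Baily--Borel compactification, on which the two pullbacks of a power of $\mathcal L$ agree. So the $\mathcal L$-height changes by $O(1)$ at each step. All these points, and the points of the correspondences joining them, have height $O(r)$.

Trivialize $\mathcal W$ on a finite open cover of $\Sh$, so that a point of $\PP$ is a point of $\Sh$ together with a matrix. On each correspondence, the two pullbacks of $\mathcal W$ are isomorphic. Each step therefore multiplies the matrix by the value of one of finitely many matrix-valued regular functions, at a point of height $O(r)$. A product of $r$ such values has height $O(r^2)$.
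\end{proof}

\section{Points on special cycles}\label{sec:points}

\begin{definition}
Let $g\in G(\Af)$ and $L=gL_0$. We say that $z(g)$ \emph{lies over} $\Lambda$ if $L\cap V=\Lambda$. It has \emph{type} $(\Lambda,j,\lambda)$ if moreover
\begin{enumerate}
\item $L\cap P$ contains a sublattice isometric to $\EE^j$, and
\item $|l_P|\ge1/\lambda$ for all $l\in L$ not in $V$.
\end{enumerate}
\end{definition}

We call the copies of $\EE$ in (1) \emph{spare blocks}. Equivalent points have the same types. Since $\rho$ acts trivially on $P$, an element $\theta\in\Gamma$ sends points of type $(\Lambda,j,\lambda)$ to points of type $(\rho(\theta)\Lambda,j,\lambda)$.

\subsection{Counting}
\begin{lemma}\label{lem:count}
Let $Z>1$ be a power of $\ell$, and let $\Lambda$ be $\Gamma$-conjugate to a lattice between $Z\Lambda_0$ and $\Lambda_0$. The points over $\Lambda$ have degree $O(Z^{2dn^2})$, and form $O(Z^{21d^2n^2k})$ equivalence classes. Each class contains a point of height $O(\log^2Z)$.
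\end{lemma}
\begin{proof}
We may assume $Z\Lambda_0\subseteq\Lambda\subseteq\Lambda_0$. Let $L=gL_0$ satisfy $L\cap V=\Lambda$. The projection of $L$ to $V$ lies in $\Lambda^\vee$. So for a suitable fixed integer $c$, any $\theta$ acting trivially on $L_V/cZ^2L_V$ satisfies $g^{-1}\rho(\theta)g\in K$. This bounds the degree.

Set $L_P=L\cap P$. The group $L/(\Lambda\oplus L_P)$ embeds in $\Lambda^\vee/\Lambda$. Hence $\det L_P$ divides $\det L\cdot\det\Lambda$, which divides a fixed multiple of $Z^{2dn}$. Maximal even lattices in $P$ form finitely many $G_P(\Q)$-orbits. After passing to an equivalent point, $L_P$ therefore has index $I\ll Z^{dn}$ in one of finitely many fixed lattices.

By Hermite normal form, $\Z^{8dk}$ has at most $I^{16dk}$ subgroups of index $I$. This leaves $O(Z^{17d^2nk})$ choices for $L_P$. Next, $L/(\Lambda\oplus L_P)$ is generated by $dn$ elements of the discriminant group of $\Lambda\oplus L_P$, which has order $O(Z^{4dn})$. This leaves $O(Z^{4d^2n^2})$ choices for $L$. Each $L$ comes from $O(1)$ cosets $gK$, and the count follows.

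For these representatives, we have $cZ^{2dn}L_0\subseteq L\subseteq(cZ^{2dn})^{-1}L_0$ with a fixed integer $c$. So the prime-to-$\ell$ part of $g$ lies in a fixed compact set. By the Cartan decomposition, $g_\ell$ is a product of $O(\log Z)$ elements of a fixed compact set. Now apply Lemma \ref{lem:Hecke}.
\end{proof}

\subsection{Spheres}
The next proposition is the main geometric step.

\begin{proposition}\label{prop:sphere}
Let $m$ be large, and let $\Lambda\supseteq\Lambda'$ be a pair from \eqref{eq:pair} with $Z\ge m^\alpha$. Let $z(g)$ have type $(\Lambda',j,\lambda)$, where $j\ge j_1$ and $1\le\lambda\le m$. There is a homomorphism $\varphi\colon\SO_6\to G_\R$, from the compact special orthogonal group, with the following properties.
\begin{enumerate}
\item The image of $\varphi$ fixes $\eta$, and $\|d\varphi\|\ll1$.
\item On an $O(m^{-dn^2-1})$-dense subset of $\SO_6(\R)$, the value $r$ of $\varphi$ lies in $G(\Q)$, and $[r,g]$ has type $(\Lambda,j-j_1,C\lambda^2)$.
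\end{enumerate}
\end{proposition}
\begin{proof}
Set $L=gL_0$ and $R=\delta m^{\alpha-1}$, so that $|R\gamma^*|\ll1/m$. Choose $v_1\in\Lambda$ with $(v_1,\gamma^*)=1$, and set $\Lambda^\gamma=\Lambda\cap\gamma^\perp$. Then
\[
\Lambda=\Lambda^\gamma\oplus\OO v_1,\qquad\Lambda'=\Lambda^\gamma\oplus\OO mv_1 .
\]

\emph{Step 1: a short vector.} Since $\delta L^\vee\subseteq L$, the projection of $L$ to $V$ contains $\delta\Lambda'^\vee$. This contains $v_1$, because $\Lambda\subseteq\delta L_V$. It also contains $R\gamma^*$. The dual of $L\cap P$ is the projection of $L^\vee$ to $P$, which has no nonzero vector shorter than $1/(\delta\lambda)$. By (T), there is $p_1\in P$ with
\[
v_1-R\gamma^*+p_1\in L,\qquad|p_1|\ll\lambda .
\]
We may take $p_1$ orthogonal to the spare blocks. The element
\[
Q(-R\gamma^*+p_1)=Q(v_1-R\gamma^*+p_1)-Q(v_1)+2R
\]
lies in $2\OO$, and its conjugates are $O(\lambda^2)$.

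Regard $e$ as an element of the first spare block. By Lemma \ref{lem:fill}, there is $p_2$ in the next $j_0$ spare blocks such that
\[
p=p_1+e+p_2,\qquad w=-R\gamma^*+p
\]
satisfy $Q(w)=2q$, for a rational integer $q$ with $1\le q\ll\lambda^2$. We have $v_1+w\in L$, and hence $mw\in L$. At each real place $Q(p)\ge2$ and $Q(w)=Q(p)+O(m^{-2})$. Thus $|p|\ll\lambda$ and $|w|^2\ll q$, and $Q(w)\le2Q(p)$ at each real place.

\emph{Step 2: the rotations.} Let $\EE'$ be one more spare block, containing $e_1,\dots,e_5$. The $\Q$-span $\mathcal N$ of $w,e_1,\dots,e_5$ is a positive definite quadratic space over $\Q$. Its special orthogonal group acts $F$-linearly on $F\mathcal N$, and trivially on the orthogonal complement. The orthonormal basis $w/\sqrt{2q}$, $e_i/\sqrt2$ then defines $\varphi$. This basis is bounded, and it is orthogonal to $\eta$ by \eqref{eq:assumption}. This proves (1).

The projection of $v\in V$ to $F\mathcal N$ is $(v,\gamma^*)w_0$, where $w_0=-Rw/(2q)$. For $r\in\SO(\mathcal N)$, write $rw_0-w_0=tw+y$ with $y=\sum y_ie_i$. Then
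\begin{equation}\label{eq:rotation}
rv=v+(v,\gamma^*)(tw+y)\quad(v\in V),\qquad y_1^2+\dots+y_5^2=Rt-qt^2 .
\end{equation}
Call a rational $r$ \emph{admissible} if $t\in1+m\Z$ and all $y_i\in\Z$. In that case $r\Lambda\subseteq L$.

\emph{Step 3: density.} In the coordinates $(\sqrt q\,t,y_1,\dots,y_5)$, the second equation of \eqref{eq:rotation} is a sphere of radius $R/(2\sqrt q)\gg m^{\alpha-2}$. Rescale it to radius $1$. The hyperplanes $t\in1+m\Z$ are then $O(m^{4-\alpha})$ apart, so every point of the sphere is within $O(m^{(4-\alpha)/2})$ of one of the corresponding slices. By (S), the integral points of a slice are $O(m^{2(2-\alpha)/5})$-dense in it.

The rational rotations carrying $w_0$ to a given rational point of the sphere are dense among the real ones, by Witt's theorem and the Cayley transform. Since $2(\alpha-4)/5\ge dn^2+1$, admissible elements are $O(m^{-dn^2-1})$-dense in $\SO_6(\R)$.

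\emph{Step 4: the type.} Let $r$ be admissible. The lattice attached to $[r,g]$ is $r^{-1}L$, and it contains the $j-j_1$ unused spare blocks. Set $\varepsilon=c\lambda^{-2}$ for a small constant $c$. It remains to show that
\begin{equation}\label{eq:claim}
l\in L\ \text{ and }\ |(r^{-1}l)_P|\le\varepsilon\qquad\Longrightarrow\qquad l\in r\Lambda .
\end{equation}
Since $r$ is bounded, \eqref{eq:rotation} gives $l=v+\xi(tw+y)+O(\varepsilon)$ for some $v\in V$ and $\xi\in F$. Let $a=(l,e')\in\OO$, with $e'$ taken in the first spare block. Let $y'\in\EE'$ be the component of $l$ in that block. Then $a=\xi t+O(\varepsilon)$ and $y'=\xi y+O(\varepsilon)$.

The vector $l-a(v_1+w)-y'\in L$ thus has $P$-component $O(\varepsilon\lambda)$. For small $c$ this is less than $1/\lambda$, so the vector lies in $\Lambda'$. Hence $l\in\Lambda+\OO w+\EE'$. By \eqref{eq:rotation}, we can subtract an element of $r\Lambda$ and assume $l\in Fw\oplus F\EE'$. This space is totally definite and $r$-stable. By the last inequality of Step 1,
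\[
\tr_{F/\Q}Q(l)=\tr_{F/\Q}Q(r^{-1}l)\le2\,|(r^{-1}l)_P|^2<1 .
\]
The left side is an integer, so $l=0$. This proves \eqref{eq:claim}.
\end{proof}

\subsection{Grids}
The following construction takes the place of a zero estimate.

\begin{proposition}\label{prop:grid}
Let $b$ be a large power of $\ell$, and set $Y=b^J$. There are an integer $D\asymp Y$ and a set $\Sigma$ of points of type $(Y\Lambda_0,sj_1,Cb)$, with
\[
\#\Sigma\gg Y^{8dn(k-k_0)},
\]
such that every function $\Sigma\to\C$ is a polynomial of degree at most $D$ in the $\phi_i$.
\end{proposition}
\begin{proof}
Identify $\Lambda_0$ with $\OO^n$, with coordinates $\xi_1,\dots,\xi_n$. Fix a small $\kappa>0$. There is an $F\otimes\R$-linear endomorphism $h_0=1+O(\kappa)$ of $V\otimes_\Q\R$ with $Q(\xi)-Q(h_0\xi)=2\kappa\sum\xi_i^2$.

\emph{Step 1: the points.} We define $\OO$-linear maps $\psi=\psi_0+\psi_1+\psi_2+\psi_3\colon\Lambda_0\to L_0$, whose four components have values in mutually orthogonal summands.
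\begin{itemize}
\item The map $\psi_0\colon\Lambda_0\to L_V$ is within $O(1)$ of $Yh_0$.
\item The map $\psi_1$ sends $\xi$ to $(b^a\xi_ie)_{0\le a<J,\ 1\le i\le n}\in\EE^{nJ}$.
\item The map $\psi_2\colon\Lambda_0\to\EE^{k-k_0}$ is arbitrary, subject to its $\nu=8dn(k-k_0)$ coordinates in a fixed $\Z$-basis lying in $\{0,\dots,H-1\}$, where $H=\lfloor\kappa Y\rfloor$.
\item The map $\psi_3\colon\Lambda_0\to\EE^{j_0}$ is chosen so that $Q(\psi\xi)=Y^2Q(\xi)$.
\end{itemize}
The Gram matrix required of $\psi_3$ is even, and equals
\[
2\lfloor\kappa Y^2\rfloor I+O(\kappa^2Y^2+Y^2b^{-2}+Y)
\]
with an implied constant independent of $\kappa$. So $\psi_3$ exists by Lemma \ref{lem:fill}, if $\kappa$ is small and $b$ is large.

By Witt's theorem, $\psi/Y\colon V\to W$ extends to some $r\in G(\Q)$. Let $\Sigma$ consist of the points $[r,1]=z(r^{-1})$, one for each $\psi_2$. The map $\psi/Y$ is within $O(\sqrt\kappa)$ of the inclusion. Since $G_P(\R)$ is compact, $r$ is bounded.

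\emph{Step 2: the type.} There are $sj_1$ unused blocks. Suppose $l\in L_0$ and $|(r^{-1}l)_P|\le c/b$ for a small constant $c$. We must show $l\in\psi\Lambda_0$. We have $l=\psi\xi+O(c/b)$ for some $\xi\in F^n$. The component $\psi_1$ shows that each $b^a\xi_i$ with $a<J$ is within $O(c/b)$ of $\OO$.

Subtracting an element of $\psi\Lambda_0$, we may assume $|\xi|\ll c/b$. If the point of $\OO$ nearest to $b^a\xi_i$ is $0$, then $|b^{a+1}\xi_i|\ll c$, so the point nearest to $b^{a+1}\xi_i$ is also $0$. By induction $|\xi|\ll c/Y$. Hence $|l|\ll c$, and $l=0$.

\emph{Step 3: interpolation.} The coordinates of $\psi_2/Y$ are the values at $r$ of fixed linear functions $t_1,\dots,t_\nu$ of $r|_V$. These are holomorphic on $G(\C)/G_P(\C)$. Consider the functions
\[
\chi_a=\exp\Big(2\pi i\,\frac YH\sum_{\mu=1}^\nu a_\mu t_\mu\Big),\qquad a\in\{0,\dots,H-1\}^\nu .
\]
Their values on $\Sigma$ form the character table of $(\Z/H\Z)^\nu$, which is $H^{\nu/2}$ times a unitary matrix.

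Each $\chi_a$ is bounded by $e^{O(Y)}$ on a fixed polydisc in the coordinates $\phi_i$. For small $\kappa$, the set $\Sigma$ lies in the concentric polydisc of half the radius. Let $D$ be a large multiple of $Y$. Truncating the Taylor series of $\chi_a$ at degree $D$ changes its values on $\Sigma$ by at most $2^{-D}e^{O(Y)}\le e^{-Y}$. The matrix of values stays invertible.
\end{proof}

\part{Main theorems}\label{part:main}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proof}

\subsection{A Schwarz lemma}
Estimates of the following kind go back to Masser \cite{Mas75}. On a compact group there is a short proof.

\begin{lemma}\label{lem:Schwarz}
Let $\Phi$ be a real analytic function on $\SO_6(\R)$. Suppose that for every $r\in\SO_6(\R)$ and every unit vector $X\in\mathfrak{so}_6(\R)$, the function $t\mapsto\Phi(r\exp tX)$ extends holomorphically to $|\operatorname{Im}t|\le\varrho$, where it is bounded by $B$. If $\Phi$ vanishes to order at least $T$ on an $\varepsilon$-dense set, with $3\varepsilon\le\varrho$, then
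\[
\max|\Phi|\le B\exp\big(-T\varrho/(3\varepsilon)\big).
\]
\end{lemma}
\begin{proof}
Let $B_0=\max|\Phi|$, and assume $B_0>0$. The maximum is attained at some $r\exp t_0X$, with $r$ in the given set and $|t_0|\le\varepsilon$. By the three lines theorem, $|\Phi(r\exp tX)|\le B_0(B/B_0)^{3\varepsilon/\varrho}$ for complex $|t|\le3\varepsilon$. The usual Schwarz lemma now gives $B_0\le3^{-T}B_0(B/B_0)^{3\varepsilon/\varrho}$.
\end{proof}

\subsection{The auxiliary function}
Let $b$ be a power of $\ell$, which will tend to infinity. Set
\[
m=b^{2^{s+1}},\qquad Y_0=m^\alpha,\qquad Y=m^\beta=b^J .
\]
Take $D$ and $\Sigma$ from Proposition \ref{prop:grid}.

\begin{lemma}\label{lem:aux}
For large $b$, some $f\in\mathcal F_D$ vanishes to order $D$ at all points over $Y_0\Lambda_0$, and is not identically zero on $\Sigma$.
\end{lemma}
\begin{proof}
Choose $\#\Sigma$ monomials of degree at most $D$ which are linearly independent on $\Sigma$. It suffices to impose vanishing at one point of each equivalence class, which we choose of small height. By Lemma \ref{lem:count} and the choice of $\beta$, there are $O(Y^k)$ classes.

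The Lie algebra $\mathfrak g_P$ kills every element of $\mathcal F_D$. By the Poincar\'e--Birkhoff--Witt theorem and \eqref{eq:dim}, we therefore need to solve
\[
N_0\ll Y^k\cdot D^{8k(dn-1)+dn^2}\ll Y^{8dnk-7k+dn^2}
\]
equations of the form $(uf)(z)=0$.

For $f\in\mathcal F_D$, each number $(uf)(z)$ has degree $O(Y^{1/10})$ and height $O(D\log^2D)$, by Lemmas \ref{lem:count} and \ref{lem:derivatives}. By Liouville's inequality, it is either zero or of absolute value between $e^{-D^2}$ and $e^{D^2}$.

Cover the disc of radius $e^{D^2}$ by at most $e^{5D^2}$ squares of diameter less than $e^{-D^2}$. By \eqref{eq:constants} we have $7k>8dnk_0+dn^2+2$, so $2^{\#\Sigma}>e^{5D^2N_0}$ for large $b$. Hence there are two different subsets of our monomials whose sums have all $N_0$ values in the same squares. Take $f$ to be the difference of these sums.
\end{proof}

\subsection{Extrapolation}\label{ssec:extrapolation}
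Concatenating $\beta-\alpha$ chains from Lemma \ref{lem:chain} gives a chain
\[
Y_0\Lambda_0=\Lambda^{(0)}\supseteq\Lambda^{(1)}\supseteq\dots\supseteq\Lambda^{(s)}=Y\Lambda_0 .
\]
Let $C\ge1$ be a constant valid in both Proposition \ref{prop:sphere} and Proposition \ref{prop:grid}. Set $\lambda_s=Cb$ and $\lambda_{i-1}=C\lambda_i^2$. Then every $\lambda_i$ is $O(b^{2^s})$, hence at most $m$ for large $b$.

\begin{proposition}\label{prop:extrapolate}
For large $b$ and $0\le i\le s$, the function $f$ of Lemma \ref{lem:aux} vanishes to order $D/2^i$ at all points of type $(\Lambda^{(i)},ij_1,\lambda_i)$.
\end{proposition}
\begin{proof}
The case $i=0$ holds by construction. Let $i\ge1$, and assume the claim for $i-1$. Since $f$ and $\mathfrak h$ are defined over $E$, both claims are unchanged if we conjugate the lattices by $\Gamma$. So we may replace $\Lambda^{(i-1)}\supseteq\Lambda^{(i)}$ by a pair $\Lambda\supseteq\Lambda'$ satisfying \eqref{eq:pair}.

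Let $z(g)$ have type $(\Lambda',ij_1,\lambda_i)$, and let $u$ be a word of length less than $T=D/2^i$. Take $\varphi$ from Proposition \ref{prop:sphere}, and set $\Phi(r)=(uf)([\varphi(r),g])$. The image of $d\varphi$ lies in $\mathfrak h\otimes\C$. By the inductive hypothesis, $\Phi$ vanishes to order at least $T$ on an $O(m^{-dn^2-1})$-dense set.

Since $\|d\varphi\|\ll1$, there is a fixed $\varrho>0$ such that $\varphi(r\exp tX)\in G(\R)\mathcal K$ for all real $r$, all unit vectors $X$, and $|\operatorname{Im}t|\le\varrho$. Lemmas \ref{lem:derivatives} and \ref{lem:Schwarz} give
\begin{equation}\label{eq:small}
\log|(uf)(z(g))|\le O(D\log D)-c'Dm^{dn^2+1}\le-cDm^{dn^2+1}
\end{equation}
for some constants $c,c'>0$. This holds at every point of type $(\Lambda',ij_1,\lambda_i)$.

To prove vanishing, we may choose $z(g)$ within its equivalence class to have height $O(\log^2m)$, by Lemma \ref{lem:count}. Then $\zeta=(uf)(z(g))$ has height $O(D\log^2m)$. If $\theta\in\Gamma$ stabilizes $\Lambda'$, then $\theta z(g)$ has the same type as $z(g)$, so \eqref{eq:small} holds for $\theta\zeta$. By Lemma \ref{lem:chain}, such $\theta$ form a subgroup of index $O(m^{dn^2})$ in $\Gal(\Qb/\Q)$. If $\zeta$ were nonzero, we would obtain
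\[
\mathrm h(\zeta)=\mathrm h(\zeta^{-1})\gg m^{-dn^2}\cdot Dm^{dn^2+1}=Dm .
\]
This is impossible for large $b$. So $\zeta=0$.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{thm:A}]
(1) Under \eqref{eq:assumption}, the case $i=s$ of Proposition \ref{prop:extrapolate} shows that $f$ vanishes on $\Sigma$. This contradicts Lemma \ref{lem:aux}.

(2) Projecting $\gamma$, we may assume that $V$ has no nonzero Hodge vectors. Suppose $(\gamma,\eta)=a\in\Qb$. Form $V\oplus Fv_0$, where $v_0$ is a Hodge vector with $Q(v_0)=1$. The sub-Hodge structure generated by $\gamma+v_0$ contains $v_0$, because projection onto the Hodge vectors preserves every sub-Hodge structure. Let $v_{0,\sigma}$ be the $\sigma$-component of $v_0$. We have $(\gamma+v_0,\eta-av_{0,\sigma})=0$, so part (1) gives $a=0$.
\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{Partial special divisors}
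\begin{proof}[Proof of Theorem \ref{thm:B}]
The Hodge filtration is defined over $\Qb$, so the line of type $(1,-1)$ in $x_\sigma\otimes\C$ is spanned by some $\eta\in V_{\dR,\sigma}$. By hypothesis $(\gamma,\eta)=0$. Take $U=V_\gamma$. By Theorem \ref{thm:A}(1), the real space $U_\sigma$ is orthogonal to $\eta$, and hence to $x_\sigma$. It is therefore positive definite. Since $U$ and $U^\perp$ are sub-Hodge structures, each Hodge line lies in the complexification of one of them.
\end{proof}

\subsection{Real multiplication}\label{ssec:RM}
Let $A$ and $A'$ over $\Qb$ have real multiplication by $F$, with rational homology $H$ and $H'$. Choose $F$-bilinear polarizations, and write $\langle-,-\rangle$ for the one on $H$. The space $V=\Hom_F(H,H')$ with the form $Q=\det$ has signature $(2,2)$ at each place. The antiholomorphic maps form a negative plane, and this gives an algebraic point $x$.

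For $a\in H$ and $a'\in H'$, write $a\otimes a'\in V$ for the map $v\mapsto\langle a,v\rangle a'$. The form $2\pi i\langle-,-\rangle$ is algebraic on de Rham homology. So the linear forms $(-,\eta)$ with $\eta\in V_{\dR,\sigma}$ have the $\Qb$-basis
\begin{equation}\label{eq:products}
a\otimes a'\longmapsto\frac1{2\pi i}\int_a\alpha_\mu\int_{a'}\alpha'_\nu\qquad(1\le\mu,\nu\le2).
\end{equation}

Let $\mathrm{Hg}\subseteq\Res_{F/\Q}(\SL_2\times\SL_2)$ be the Hodge group of $A\times A'$, and let $\mathrm{Hg}_\sigma$ be its image at the place $\sigma$. Since $\mathrm{Hg}(\Q)$ is Zariski dense, an element of $V$ fixed by $\mathrm{Hg}_\sigma$ is a Hodge vector. For the same reason, if $A$ is not CM, then $\mathrm{Hg}_\sigma$ has noncommutative image in the first factor $\SL_2$. Being reductive, it surjects onto that factor.

\begin{proof}[Proof of Corollary \ref{cor:leaf}]
Take $A=A_\tau$ and $A'=A_{\tau'}$, so that $H=H'=F^2$. Let $\gamma$ be the identity map. It is holomorphic at $\sigma$, so $x\in\DD_\sigma(\gamma)$. By the proof of Theorem \ref{thm:B}, the space $V_\gamma$ is definite at $\sigma$. The $\mathrm{Hg}_\sigma(\R)$-orbit of $\gamma$ is thus bounded, and $\mathrm{Hg}_\sigma$ cannot contain $\SL_2\times1$.

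By Goursat's lemma, $\mathrm{Hg}_\sigma$ has Lie algebra $\mathfrak{sl}_2(\R)$. It therefore acts trivially on any representation with a definite invariant form. So $\gamma$ is a Hodge vector, which means that $\tau=\tau'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quadratic}]
For (1), take $A'=A$, and replace $V$ by its trace zero part. This is irreducible of dimension $3$, and contains $a\otimes a$.

For (2), the group $\mathrm{Hg}_\sigma$ surjects onto both factors. If it were a proper subgroup of $\SL_2\times\SL_2$, it would fix a nonzero vector of $V_\sigma\otimes\C$. There would then be a nonzero Hodge vector, that is, an $F$-linear isogeny up to scaling. So $V$ is irreducible.

In both cases, apply \eqref{eq:indep} and \eqref{eq:products}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Faltings}]
Let $A'$ be the complex conjugate of $A$, with the conjugate cycles $\bar a_i$ and the conjugate differential $\alpha_1'$. Take $\gamma=a_2\otimes\bar a_1-a_1\otimes\bar a_2$. The form \eqref{eq:products} with $\mu=\nu=1$ kills all Hodge vectors. Its value on $\gamma$ is $\pi^{-1}\operatorname{Im}\big(\overline{\omega(a_1)}\,\omega(a_2)\big)$, which is nonzero. Apply Theorem \ref{thm:A}(2).

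For a newform $f$, take $A$ to be the associated abelian variety, which has real multiplication by the Hecke field. Let $\alpha_1$ correspond to $2\pi if(z)\,dz$. Riemann's bilinear relation shows that $\operatorname{Im}\big(\overline{\omega(a_1)}\,\omega(a_2)\big)$ is a nonzero algebraic multiple of $\pi^2\langle f,f\rangle$; see \cite{Shi77}.
\end{proof}

\end{document}
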